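\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\BB}{\mathbb B}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\E}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{ex}[subsection]{Example}

\title[Support loci on quasiprojective varieties]
{Integrability and linearity of cohomology support loci on quasiprojective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Green and Lazarsfeld \cite{gl} showed that, on a smooth projective variety, the line bundles in $\Pic^0$ with nonzero cohomology in a given degree make up finitely many translates of abelian subvarieties. Arapura took this in two directions. In \cite{a1} the variety may be open, but the rank is one. In \cite{a2} the rank is arbitrary, but the variety is projective, and the main theorem is this:

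\begin{thm}\label{thm:ar} (Arapura) Let $X$ be smooth and projective. In the moduli space of rank $n$ Higgs bundles with vanishing Chern classes, consider the closed set where the $k$th cohomology has dimension at least $m$. If an irreducible component of it contains a stable point, then the general fibers of Hitchin's map on the normalization of that component are disjoint unions of abelian varieties.
\end{thm}

Three things are lost in comparison with rank one. The variety has to be compact, some components are excluded, and the abelian varieties are not located inside any Picard variety. This paper removes all three limitations.

Let $X=\bar X-D$, where $\bar X$ is a connected smooth complex projective variety and $D$ is a simple normal crossing divisor, possibly empty. A \emph{type} $c$ consists of a rank $n$ and, for each component of $D$, a characteristic polynomial for the local monodromy. The eigenvalues can be any nonzero complex numbers, and no condition is put on the Jordan blocks. The semisimple local systems of type $c$ form an affine variety $M_B(X,c)$, and as $c$ varies these varieties partition the whole character variety. For a fixed semisimple local system $U$, for instance $U=\C$, put
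$$\Sigma^k_m(X,U,c)=\{V\in M_B(X,c)\mid \dim H^k(X,U\otimes V)\ge m\}.$$

By work of Simpson, Jost--Zuo and Mochizuki, $V$ corresponds to a parabolic Higgs bundle $(E_*,\theta)$ on $(\bar X,D)$. So there is a Hitchin map
$$h(V)=(\tr\theta,\dots,\tr\theta^n)\in \BB(X)=\bigoplus_{i=1}^nH^0(\bar X,S^i\Omega^1_{\bar X}(\log D)).$$
Restriction to a general complete intersection curve $\bar C\subseteq\bar X$ of high degree embeds $M_B(X,c)$, as a set, in a moduli space $M_{Dol}$ of parabolic Higgs bundles on $\bar C$. It also embeds $\BB(X)$ in the Hitchin base of that space. The main result, proved in section 6, refers to the algebraic structure of $M_{Dol}$.

\begin{thm}\label{thm:main} Let $X$ be any smooth quasiprojective variety and $Z$ any irreducible component of $\Sigma^k_m(X,U,c)$. Then $Z$ is also an irreducible Zariski closed subset of $M_{Dol}$, and it has even dimension $2d$. The image $B=h(Z)$ has dimension $d$, and every fiber of $h:Z\to B$ has pure dimension $d$. The general fibers lie in the smooth locus of $Z$, and their connected components are lagrangian abelian varieties.
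\end{thm}

No stable point is needed, and neither is normalization. The case $m=0$ covers every component of every $M_B(X,c)$.

The second result locates the fibers. For $b\in B$, let $Y_b\to\bar C$ be the normalization of the reduced spectral curve, $\eta$ its tautological $1$-form, and $r$ the locally constant function on $Y_b$ giving the multiplicity of $\eta$ as an eigenvalue. A Higgs bundle over $b$ has a generalized eigenbundle of rank $r$ on $Y_b$. Denote its determinant by $\delta\in\Pic(Y_b)$.

\begin{thm}\label{thm:main2} For general $b\in B$ there is an abelian subvariety $A_b\subseteq\Pic^0(Y_b)$ such that $\delta$ induces a finite \'etale map from each component of $Z\cap h^{-1}(b)$ onto a translate of $A_b$. The subvariety $A_b$ is determined by $B$ alone: its tangent space consists of the complex conjugates of the derivatives of $r\eta$ along $T_bB$.
\end{thm}

The spectral curves may be singular, reducible or nonreduced over all of $B$. In rank one this is the linearity of Green and Lazarsfeld. To our knowledge theorem \ref{thm:main2} is new in higher rank even for projective $X$. We do not prove that the translates are torsion, as Simpson \cite{s3} did in rank one, and we do not treat irregular singularities.

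Much is known for the full moduli space of a curve. Integrability is due to Hitchin \cite{h2} in the compact case and to Bottacin \cite{bo} and Markman \cite{ma} in the presence of poles. Parabolic versions are in \cite{bkv,sww,ll}. For projective varieties of higher dimension, Biswas \cite{bis} studied Poisson commutativity, and Donagi and Markman \cite{dm} treated smooth spectral covers. For open varieties, the closest work that we know of is by Bakker, Brunebarbe and Tsimerman \cite{bbt}. They study subsets of character varieties that are stable under scaling of the Higgs field, with a view to the Shafarevich conjecture.

The idea that support loci are quaternionic comes from Deligne and Simpson \cite{s3} and from \cite{a2}. We also take from \cite{a2} the restriction to a curve and the topological bound on the dimension of the fibers. However, being quaternionic does not by itself make a subvariety integrable (remark \ref{rem:gap}), so we do not use theorem \ref{thm:ar}, and we obtain it as a special case. Our argument is a comparison of growth rates. Under $\theta\mapsto t\theta$, the Poisson bracket on $Z$ of two Hitchin functions of degrees $i$ and $j$ is multiplied by $t^{i+j-1}$, while the metric bounds it by $O(t^{i+j-2})$. Scaling changes the type $c$, but the bound is insensitive to this. Theorem \ref{thm:main2} comes from averaging the Betti complex structure over a fiber, which produces a Chern class.

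Sections 2 and 3 prepare the moduli spaces. Sections 4 and 5 prove both theorems for a general class of subsets, and section 6 shows that support loci belong to this class. Examples are given at the end. Varieties are reduced, but may be reducible.

\section{Tame harmonic bundles}

A harmonic bundle $(E,\theta)$ on $X$ is \emph{tame} if each $\tr\theta^i$ extends to a section of $S^i\Omega^1_{\bar X}(\log D)$. For a real vector $a=(a_i)$, the holomorphic sections of norm $O(\prod|z_i|^{-a_i-\epsilon})$ for all $\epsilon>0$ then form a vector bundle $E_a$ on $\bar X$. Here the $z_i$ are local equations of the components of $D$. The family $E_*$ together with $\theta$ is a parabolic Higgs bundle. It is \emph{purely imaginary} if the eigenvalues of the residues of $\theta$ are.

\begin{thm}\label{thm:corr} (\cite{s1}, \cite{jz}, \cite[Theorem 1.4]{m1}, \cite[Part 5]{m2}) The following objects correspond bijectively, up to isomorphism:
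\begin{enumerate}
\item semisimple local systems on $X$;
\item tame purely imaginary harmonic bundles on $X$;
\item purely imaginary polystable parabolic Higgs bundles on $(\bar X,D)$ with trivial characteristic numbers.
\end{enumerate}
The correspondence respects sums, tensor products, and restriction to curves transverse to $D$. At a puncture of a curve, the generalized $\alpha$-eigenspace of the residue on $E_a/E_{<a}$, for $-1<a\le0$, has the same Jordan block sizes as the generalized eigenspace of the monodromy for the eigenvalue $\exp(2\pi\sqrt{-1}\,a+4\pi\operatorname{Im}\alpha)$.
\end{thm}

Thus $c$ is equivalent to the data of the weights $a$ and the eigenvalues $\alpha$. For $t>0$, let $tV$ be the local system corresponding to $(E_*,t\theta)$. Its type $c_t$ is obtained by replacing each eigenvalue $\zeta$ by $\zeta|\zeta|^{t-1}$.

From here to the end of section 5 we work on a curve $C=\bar C-D$, and write $M_B(c)=M_B(C,c)$.

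\begin{thm}\label{thm:yo} (Yokogawa \cite{y}) The polystable parabolic Higgs bundles of parabolic degree zero and type $c$ are the points of a quasiprojective coarse moduli space $M_{Dol}(c)$, on which $h$ is a proper morphism.
\end{thm}

The weights in \cite{y} are rational. This is harmless, because stability and semistability depend only on the signs of finitely many affine functions of the weights with integer coefficients. Prescribing the eigenvalues $\alpha$ is a closed condition. Scaling is an algebraic isomorphism $M_{Dol}(c)\to M_{Dol}(c_t)$.

Near a puncture, write $z=\exp(\sqrt{-1}\,x-y)$ with $y\ge1$. We need two forms of Simpson's main estimate.

\begin{thm}\label{thm:est} (\cite[section 2]{s1}, \cite[chapter 7]{m2}, \cite[section 2]{m4})
\begin{enumerate}
\item[(a)] Let $\theta=f\,dz$ be the Higgs field of a harmonic bundle on the unit disc, with eigenvalues bounded by $M$. Then $|f|\le N(1+M)$ for $|z|\le1/2$, where $N$ depends only on the rank.
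\item[(b)] Let $\theta=f\,dz/z$ near a puncture, for a harmonic bundle of type $c$ on $C$. Then $|[f,f^*]|\le N/y^2$ and $|f+f^*|\le N/y$ for $y\ge y_0$. The constants depend only on $c$ and on a bound for $h(E,\theta)$.
\end{enumerate}
\end{thm}

The second inequality in (b) uses that the residues are purely imaginary.

\begin{prop}\label{prop:homeo} The bijection between $M_B(c)$ and $M_{Dol}(c)$ is a homeomorphism for the classical topologies.
\end{prop}

This is due to Simpson \cite{s2} when $D=\emptyset$, and it is proved in \cite{bbt} for unipotent monodromy. See also \cite[Theorem 3.1]{sh}. Since we need it for all types and at all points, we include a proof, following the methods of \cite{s2,jz,m1}.

\begin{lemma}\label{lem:cpt} If $h(V_j)$ is bounded, then a subsequence of $V_j$ converges to one and the same point in $M_B(c)$ and in $M_{Dol}(c)$.
\end{lemma}

\begin{proof} Let $(E^j,\theta_j)$ be the harmonic bundles. By \ref{thm:est}(a), their Higgs fields, and hence their curvatures, are uniformly bounded on compact sets. By Uhlenbeck compactness and elliptic regularity, a subsequence converges smoothly on compact sets, after unitary gauge transformations, to a harmonic bundle $(E,\theta)$. This is tame and purely imaginary, because $\tr\theta^i=\lim\tr\theta_j^i$. So its local system $V$ is semisimple. The monodromies converge, so $V$ has type $c$ and $V_j\to V$ in $M_B(c)$. In particular $\deg E^j_a=\deg E_a$ for all $a$.

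Let $s$ be a section of $E^j_a$ near a puncture. By \ref{thm:est}(b), the function $\log|s|-ay-N\log y$ is subharmonic for $y\ge y_0$, for some $N$ and $y_0$ independent of $j$. It is at most $\epsilon y+O(1)$ for every $\epsilon>0$, so the maximum principle gives
\begin{equation}\label{eq:growth}
|s|\le \mathrm{const}\cdot e^{ay}y^N\max_{y=y_0}|s|
\end{equation}
uniformly in $j$.

The $E^j_*$ lie in a bounded family. So if $L$ is a line bundle of large degree on $\bar C$, the bundles $E^j_a\otimes L$ and $E_a\otimes L$ with $-1\le a\le0$ are globally generated and have no $H^1$. Give $H^0(E^j_a\otimes L)$ the $L^2$ norm over the complement of the ends $y>y_0+1$. By (\ref{eq:growth}) and elliptic estimates, orthonormal bases subconverge on compact subsets of $C$ to orthonormal sections of $E_a\otimes L$. These form a basis, by Riemann--Roch.

Apply this also to $L\otimes\Omega^1_{\bar C}(\log D)$ and to $L\otimes L'$ with $L'$ very ample. In the resulting bases, the subspaces $H^0(E^j_a\otimes L)\subseteq H^0(E^j_0\otimes L)$, the multiplications by sections of $L'$, and the maps induced by $\theta_j$ converge to those of $E$. These data are coordinates on the parameter scheme of which $M_{Dol}(c)$ is a quotient. Therefore $V_j\to V$ in $M_{Dol}(c)$.
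\end{proof}

\begin{lemma}\label{lem:energy} The map $h$ is bounded on compact subsets of $M_B(c)$.
\end{lemma}

\begin{proof} By the Kempf--Ness theorem, a compact subset is represented by a bounded set of semisimple representations. View a hermitian metric $u$ on a flat bundle as an equivariant map to $Gl_n(\C)/U_n$. Normalize distances so that $|du|$ is the norm of the selfadjoint part of the connection. Let $u$ be the harmonic metric, so that $|du|=|\theta+\theta^*|$. Let $C_T$ be the surface obtained by removing the ends $y>T$.

We construct a comparison metric $u'$. On an end, write the monodromy as $\exp(2\pi G)$ with $G$ bounded, and make $G$ upper triangular by a unitary change of basis. The norm $\ell$ of the real part of its diagonal depends only on $c$. Take the frame $e_1,\dots,e_n$ in which the connection is $d-G\,dx$, and declare the vectors $y^{-i}e_i$ to be orthonormal. The entries of $G$ above the diagonal become $O(1/y)$. Hence
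$$|du'|^2=\ell^2+O(y^{-2}),\qquad|\partial_yu'|=O(1/y),$$
uniformly over our set of representations. Extend $u'$ over $C_1$ with uniformly bounded energy.

Energy is convex along the geodesic homotopy from $u$ to $u'$, and its first variation at $u$ is a boundary term. So
$$\int_{C_T}|du|^2\le\int_{C_T}|du'|^2+2\int_{\partial C_T}|\partial_yu|\operatorname{dist}(u,u').$$
For each individual representation, \ref{thm:est}(b) gives $|\partial_yu|=O(1/y)$. Consequently $\operatorname{dist}(u,u')=O(\log y)$, and the last integral tends to $0$ as $T\to\infty$.

The monodromy moves every point of $Gl_n(\C)/U_n$ by at least $2\pi\ell$. Thus $\int_0^{2\pi}|du|^2dx\ge2\pi\ell^2$ on every circle of the end. Subtracting the contribution of the ends and letting $T\to\infty$, we get a uniform bound for $\int_{C_1}|\theta|^2$. This bounds $\int_{C_1}|\tr\theta^i|^{2/i}$, and hence $h$, since $\BB(C)$ is finite dimensional.
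\end{proof}

\begin{proof}[Proof of \ref{prop:homeo}] Suppose that $V_j\to V$ in either topology. Then $h(V_j)$ is bounded, by \ref{thm:yo} or \ref{lem:energy}. By \ref{lem:cpt}, every subsequence has a further subsequence converging to $V$ in the other topology.
\end{proof}

We write $M(c)$ for the common topological space. It has a Betti and a Dolbeault algebraic structure.

\section{Quaternionic geometry of the strata}

Write a point of $M(c)$ as $\bigoplus V_i^{\oplus m_i}$, with the $V_i$ irreducible and distinct. Record the $m_i$, the ranks of the $V_i$, and the conjugacy classes of their local monodromies. This divides $M(c)$ into finitely many \emph{strata}. By \ref{thm:corr} the same strata are defined by the stable summands and their graded residues, so scaling takes strata to strata. In both algebraic structures, Luna's slice theorem shows that a stratum is a locally closed subvariety with a finite \'etale cover, obtained by ordering the $V_i$, which is open in a product of moduli spaces of irreducible objects. The following theorem is therefore obtained by treating one factor at a time.

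\begin{thm}\label{thm:hk} (Hitchin \cite{h1}, Biquard--Boalch \cite{bb}) Each stratum is smooth and hyperk\"ahler, with Dolbeault complex structure $\I$ and Betti complex structure $\J$. A tangent vector is represented by a unique $L^2$ harmonic pair $(\xi,\phi)$, where $\xi$ is the variation of $\bar\partial_E$ and $\phi$ is the variation of $\theta$. The metric is the $L^2$ metric, and
$$\I(\xi,\phi)=\sqrt{-1}\,(\xi,\phi),\qquad\J(\xi,\phi)=\sqrt{-1}\,(\phi^*,-\xi^*).$$
Up to a universal constant, the $\I$-holomorphic symplectic form is
$$\omega\big((\xi_1,\phi_1),(\xi_2,\phi_2)\big)=\int_C\tr(\xi_1\wedge\phi_2-\xi_2\wedge\phi_1).$$
\end{thm}

This is the simple pole case of \cite[Theorems 0.1 and 0.2]{bb}, where the space is constructed as a hyperk\"ahler quotient by a gauge group. The estimates there are written out for semisimple residues. Nilpotent parts require the function spaces of \cite{bi}; see \cite[Remark 2.2]{bb}.

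We record three consequences of the construction.

\begin{lemma}\label{lem:facts}
\begin{enumerate}
\item[(a)] $\I$ and $\J$ induce the same real analytic structure on a stratum.
\item[(b)] Scaling satisfies $t^*\omega=t\omega$.
\item[(c)] Let $\E$ be a holomorphic family of Higgs bundles in one stratum, parameterized by a manifold $F$, and given as a sum of families of stable bundles. The harmonic metrics on the summands can be chosen to vary smoothly. If $R$ is the resulting Chern curvature on $F\times C$, and a tangent vector $v$ to $F$ has harmonic representative $(\xi,\phi)$, then $\iota_vR|_C=\xi-\xi^*$.
\end{enumerate}
\end{lemma}

\begin{proof} Part (a) holds on any hyperk\"ahler manifold: the metric is Einstein, and holomorphic coordinates for either structure are harmonic.

For (b), the integral defining $\omega$ is unchanged when $(\xi,\phi)$ is modified by an infinitesimal complex gauge transformation. In a deformation within a stratum, we can trivialize the parabolic bundle near $D$ and keep the graded residue constant. This gives a representative in which $\xi$ has compact support in $C$ and $|\phi|=O(|z|^{\epsilon-1})$. Its image under scaling is $(\xi,t\phi)$, which is of the same kind, and the integral does not involve the metric.

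For (c), the harmonic pairs are the horizontal vectors of the gauge quotient. They define a smooth unitary connection on the family in the directions of $F$, up to scalars on the stable summands. It is compatible with the holomorphic structure, because the horizontal spaces are $\I$-invariant. So it is the Chern connection, up to scalars that are constant along $C$. Finally, $\iota_vR|_C$ is the variation of the unitary connection on $C$ under parallel transport along $v$, and this variation is $\xi-\xi^*$.
\end{proof}

Let $W\subseteq M(c)$ be Zariski closed for one of the two structures. Define $W^\circ$ as the set of points with a neighbourhood in $W$ that is a $C^\infty$ submanifold of a single stratum. A subvariety of a complex manifold is smooth wherever it is a $C^\infty$ submanifold. So $W^\circ$ is a smooth, dense, Zariski open subset of $W$. The irreducible components of $W$ are the closures of the connected components of $W^\circ$.

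Call $W$ \emph{bialgebraic} if it is Zariski closed for both structures. The preceding description does not mention either structure, so \ref{prop:homeo} and \ref{thm:hk} give:

\begin{lemma}\label{lem:bialg} If $W$ is bialgebraic, its Betti and Dolbeault irreducible components coincide, and $W-W^\circ$ is bialgebraic. Each component of $W^\circ$ is a quaternionic submanifold of a stratum. In particular, it has even complex dimension and $\omega$ is nondegenerate on it.
\end{lemma}

The next criterion will spare us from constructing moduli spaces of parabolic Higgs bundles in higher dimension.

\begin{lemma}\label{lem:count} A Betti closed set $W$ which is a countable union of Dolbeault constructible sets is bialgebraic.
\end{lemma}

\begin{proof} Let $N$ be a connected component of $W^\circ$, lying in the stratum $S$. Write $W$ as a countable union of connected smooth locally closed Dolbeault subvarieties $T$, each contained in a stratum. Each $T\cap N$ is open in $T$ and is a submanifold of $N$. Countably many submanifolds of lower dimension cannot cover $N$. So for some $T$, the intersection is nonempty and open in $N$ as well.

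By \ref{lem:facts}(a), $T$ and $N$ are connected real analytic submanifolds of $S$, and $\bar T\cap S$ and $\bar N\cap S$ are closed real analytic subsets. The identity theorem gives $T\subseteq\bar N$ and $N\subseteq\bar T$. Thus the component $\bar N=\bar T$ of $W$ is Dolbeault closed.
\end{proof}

\section{Lagrangian maps}

\begin{remark}\label{rem:gap} It is asserted in \cite[3.2]{a2} that a lagrangian map on a hyperk\"ahler manifold remains generically lagrangian on any quaternionic submanifold. This needs a further hypothesis. On $\C^2\times\C^2$ with $\J(q,p)=(-\bar p,\bar q)$, the projection to $p$ is lagrangian. The subspace $p=(-q_2,q_1)$ is quaternionic, and the projection is injective on it.
\end{remark}

Call $W\subseteq M(c)$ \emph{admissible} if $tW\subseteq M(c_t)$ is bialgebraic for every $t>0$. Scaling is a Dolbeault isomorphism which preserves strata, so $(tW)^\circ=tW^\circ$. By \ref{lem:bialg}, if $W$ is admissible then so are $W-W^\circ$ and the irreducible components of $W$.

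\begin{prop}\label{prop:commute} If $Z$ is irreducible and admissible, then the components of $h$ Poisson commute on the symplectic manifold $(Z^\circ,\omega)$.
\end{prop}

\begin{proof} Let $\beta$ be a smooth $(1,1)$-form with values in $T_C^{\otimes i}$ and with compact support in $C$. Put
$$f(E,\theta)=\int_C\beta\,\tr\theta^i.$$
Integrals against such forms separate the points of $H^0(\bar C,S^i\Omega^1_{\bar C}(\log D))$, so they give all the linear forms on this space. It therefore suffices to treat $f$ and a second such function $g$, of degree $j$. The same formulas define $f$ and $g$ on every $M(c_t)$.

Fix $e=(E_*,\theta)\in Z^\circ$. We have $t^*f=t^if$, $t^*g=t^jg$ and $t^*\omega=t\omega$. Hence
\begin{equation}\label{eq:scale}
\{f,g\}_{tZ^\circ}(te)=t^{i+j-1}\{f,g\}_{Z^\circ}(e).
\end{equation}

Now let $t\to\infty$, and take all norms with respect to the harmonic metric of $te$. The eigenvalues of $t\theta$ are $O(t)$ on a compact neighbourhood in $C$ of the support of $\beta$. So $|t\theta|=O(t)$ on that support by \ref{thm:est}(a), which involves no data from the punctures. For a harmonic pair $(\xi,\phi)$ at $te$,
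$$|df(\xi,\phi)|=\Big|\,i\int_C\beta\,\tr\big((t\theta)^{i-1}\phi\big)\Big|\le\mathrm{const}\cdot t^{i-1}\|\phi\|_{L^2}.$$
Thus $|df|=O(t^{i-1})$ at $te$, and likewise $|dg|=O(t^{j-1})$.

The tangent space of $tZ^\circ$ is a quaternionic subspace. The restriction of $\omega$ to it is therefore standard in a unitary basis, and its inverse has a norm independent of $t$. It follows that
$$|\{f,g\}_{tZ^\circ}(te)|\le\mathrm{const}\cdot|df|\,|dg|=O(t^{i+j-2}).$$
Comparison with (\ref{eq:scale}) shows that $\{f,g\}_{Z^\circ}(e)=0$.
\end{proof}

\begin{thm}\label{thm:lagr} Let $Z$ be irreducible and admissible of dimension $2d$, and let $B=h(Z)$. Then $\dim B=d$, and all fibers of $Z\to B$ have pure dimension $d$. There is a smooth dense Zariski open set $B^\circ\subseteq B$ whose preimage lies in $Z^\circ$ and is smooth over $B^\circ$. The components of the fibers over $B^\circ$ are lagrangian abelian varieties.
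\end{thm}

\begin{proof} By \ref{prop:commute}, the differentials of the components of $h$ span isotropic subspaces of the cotangent spaces of $Z^\circ$. So $\dim B\le d$.

For the opposite inequality we follow \cite[4.12]{a2}. Let $F$ be an irreducible component of any fiber. It is a projective subvariety of the quasiprojective Dolbeault variety $Z$, so its class in $H_{2\dim F}(Z,\Q)$ is nonzero. With its Betti structure $Z$ is affine of dimension $2d$, so it has no homology above degree $2d$ \cite{n}. Hence
$$d\ge\dim F\ge2d-\dim B\ge d,$$
and equality holds throughout.

The components of $Z-Z^\circ$ are admissible and have dimension less than $2d$. By what was just proved, their images have dimension less than $d$. Remove these images from $B$, along with the singular locus of $B$ and the closure of the set of critical values. Over the remaining set $B^\circ$, the map is smooth and proper. The hamiltonian vector fields of $d$ local coordinates on $B^\circ$ commute and trivialize the tangent bundle of each fiber. So each component of a fiber is lagrangian and is a projective complex torus.
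\end{proof}

\section{Linearity}

Let $Z$ be as in \ref{thm:lagr}. For $b\in B$, the spectral curve is defined by $\det(\eta-\theta)=0$ in the total space of $\Omega^1_{\bar C}(\log D)$. Let $\pi:Y_b\to\bar C$ be the normalization of its reduction, which may be disconnected. Let $r$ be the multiplicity function. For $(E_*,\theta)\in h^{-1}(b)$ define
$$\delta(E_*,\theta)=\det\ker\big((\pi^*\theta-\eta)^n\big)\in\Pic(Y_b),$$
where the kernel is taken in $\pi^*E_0$.

Shrink $B^\circ$ so that the $Y_b$ form a smooth projective family, with constant multiplicities. Given $w\in T_bB^\circ$, differentiate the eigenforms of $\theta$ along $w$, keeping the point of $C$ fixed. This gives a holomorphic $1$-form $\dot\eta(w)$ on the complement of a finite subset of $Y_b$. The linear map $w\mapsto\dot\eta(w)$ is injective, because $\tr\theta^i$ is the sum of $r\eta^i$ over the sheets of $\pi$.

\begin{thm}\label{thm:lin} For $b\in B^\circ$, the forms $r\dot\eta(w)$ are holomorphic on $Y_b$. Their conjugates make up the tangent space of a $d$-dimensional abelian subvariety $A_b\subseteq\Pic^0(Y_b)$. If $F$ is a component of $Z\cap h^{-1}(b)$, then $\delta$ agrees on a dense Zariski open subset of $F$ with a finite \'etale morphism from $F$ onto a translate of $A_b$.
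\end{thm}

\begin{proof} We first replace $F$ by a finite \'etale cover over which there is an algebraic family $\E$ of parabolic Higgs bundles, as in \ref{lem:facts}(c). To do so, order the stable summands. The obstruction to a family for each summand is a Brauer class, which comes from some $H^2(F,\mu_N)$, and multiplication by $N$ on $F$ kills this group.

Taking the determinant of the above kernel on $F\times Y_b$ gives a line bundle $\mathcal L$. By generic flatness, the associated morphism $F\to\Pic(Y_b)$ agrees with $\delta$ on a dense open set. In particular it descends to the original $F$. We denote it by $\delta$ again. Like any morphism between abelian varieties, it is a homomorphism up to translation.

Let $v$ be a translation invariant real vector field on $F$. Since $Z^\circ$ is quaternionic, $\J v$ is tangent to $Z^\circ$ along $F$. Using the Haar measure of mass one, define
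$$w(v)=\int_Fdh(\J v)\ \in T_bB.$$
As $F$ is lagrangian, $\omega(v,\cdot)$ factors through $dh$. The resulting linear form on $T_bB$ varies holomorphically along $F$, so it is constant. Its value on $w(v)$ is $\int_F\omega(v,\J v)$, a nonzero multiple of $\int_F|v|^2$. Hence $v\mapsto w(v)$ is injective, and it is bijective by dimension. We claim that
\begin{equation}\label{eq:key}
r\,\dot\eta(w(v))=-\sqrt{-1}\;\overline{\delta_*v},
\end{equation}
where $\delta_*v\in H^1(Y_b,O_{Y_b})$ is viewed as a harmonic $(0,1)$-form. This implies the theorem. Indeed, it shows that $\delta_*$ is injective and that its image is the conjugate of $r\dot\eta(T_bB)$, which does not depend on $F$.

It suffices to check (\ref{eq:key}) on one sheet of $Y_b$ over a small disc $\Delta\subset C$ on which the distinct eigenforms stay apart. Let $P$ be the holomorphic projector of $\E|_{F\times\Delta}$ onto the corresponding generalized eigenbundle, so that $r\eta=\tr(P\theta)$. Any variation of $P$ is off-diagonal for the eigenspace decomposition. Thus the derivative of $r\eta$ along a tangent vector $(\xi',\phi')$ to $Z^\circ$ is $\tr(P\phi')$. If $(\xi,\phi)$ represents $v$, then \ref{thm:hk} and \ref{lem:facts}(c) give
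\begin{equation}\label{eq:point}
r\,\dot\eta(dh(\J v))=-\sqrt{-1}\,\tr(P\xi^*)=\sqrt{-1}\,\tr(PR)(v,\partial_z)\,dz.
\end{equation}

Let $\nabla$ be the Chern connection of $\E$. The connection $P\nabla$ on the image of $P$ is compatible with the holomorphic structure. Its curvature differs from $PRP$ by a term quadratic in $\nabla P$, and this term has type $(2,0)$ since $P$ is holomorphic. So $\tr(PR)$ is the $(1,1)$-part of the curvature of a compatible connection on $\mathcal L|_{F\times\Delta}$.

On the other hand, $\mathcal L$ has a hermitian metric on all of $F\times Y_b$ whose curvature $\rho$ is harmonic, for a product metric that is flat on $F$. The two connections differ by a $(1,0)$-form $\sigma$ on $F\times\Delta$, so $\tr(PR)=\rho+\bar\partial\sigma$. The function
$$\bar\partial\sigma(v,\partial_z)=v^{0,1}\big(\sigma(\partial_z)\big)$$
has mean zero on each $F\times\{z\}$. By the K\"unneth formula, $\iota_v\rho|_{Y_b}$ is a harmonic imaginary $1$-form which is constant along $F$. Its $(0,1)$-part is the variation of the $\bar\partial$-operator of $\mathcal L$ on $Y_b$, namely $\delta_*v$. So its $(1,0)$-part is $-\overline{\delta_*v}$. Averaging (\ref{eq:point}) over $F$ now gives (\ref{eq:key}).
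\end{proof}

It follows that $B$ satisfies linear equations in the periods of $\eta$.

\begin{cor} The Hodge substructure $W_b\subseteq H^1(Y_b,\Q)$ corresponding to $A_b$ is locally constant on $B^\circ$. The periods of $r\eta$ along cycles annihilated by $W_b$ are locally constant.
\end{cor}

\begin{proof} Since $W_b^{1,0}=r\dot\eta(T_bB)$, the rational subspace $W_b$ varies continuously. It is therefore locally constant. The derivative of $\int_\gamma r\eta$ along $w$ is $\int_\gamma r\dot\eta(w)$, which vanishes if $W_b$ annihilates $\gamma$.
\end{proof}

\section{Cohomology support loci for parabolic Higgs bundles}

We return to $X=\bar X-D$ of any dimension. The following comparison is a consequence of Mochizuki's theory of mixed twistor $D$-modules.

\begin{prop}\label{prop:dol} If the semisimple local system $V$ corresponds to $(E_*,\theta)$, then
$$\dim H^k(X,V)=\dim\HH^k\big(\bar X,(E_0\otimes\Omega^\bullet_{\bar X}(\log D),\theta)\big).$$
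\end{prop}

\begin{proof} Let $\mathcal V$ be the family of $\lambda$-connections on $X\times\C$ attached to the harmonic bundle. Near each $\lambda_0\in\C$ it has a locally free logarithmic extension $Q$, whose fiber at $\lambda_0$ consists of the sections of norm $O(\prod|z_i|^{-\epsilon})$ for all $\epsilon>0$ \cite{m2}. Let $\RR$ be the ring generated by functions and the operators $\lambda\partial_i$, and let $V_0\RR$ be its logarithmic subring. We use two results of \cite{m3}.
\begin{enumerate}
\item The modules $\RR\otimes_{V_0\RR}Q(D)$ glue to an $\RR$-module $\mathcal V[*D]$ on $\bar X\times\C$, which underlies a mixed twistor $D$-module.
\item Projective direct images of mixed twistor $D$-modules are again mixed twistor $D$-modules. In particular, the hypercohomology sheaves over $\bar X$ of the de Rham complex of $\mathcal V[*D]$ are locally free on the $\lambda$-line.
\end{enumerate}
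If $D$ is given locally by $z_1\cdots z_l=0$, the symbols of $z_1\partial_1,\dots,z_l\partial_l,\partial_{l+1},\dots$ form a regular sequence. So the logarithmic Spencer resolution of $Q(D)$ stays exact after tensoring with $\RR$. Therefore the de Rham complex in (2) is quasi-isomorphic, up to a shift, to $Q\otimes\Omega^\bullet_{\bar X}(\log D)$. By (2) and base change, the hypercohomology of its fiber at $\lambda_0$ has dimension independent of $\lambda_0$.

At $\lambda_0=0$ the fiber is the complex in the statement. At $\lambda_0=1$ it is the logarithmic de Rham complex of an extension of $V$. The residues of this extension have eigenvalues $2\alpha-a$, with $\alpha$ imaginary and $-1<a\le0$. Their real parts lie in $[0,1)$, so the complex computes $H^*(X,V)$ by Deligne \cite{d}.
\end{proof}

If $\dim X=1$, put $\bar C=\bar X$. Otherwise let $\bar C$ be a general complete intersection curve of high degree, and put $C=\bar C\cap X$. Then $\bar C$ meets every component of $D$, transversally, and $\pi_1(C)\to\pi_1(X)$ is surjective \cite{gm}. Thus $c$ induces a type on $C$, which we also call $c$, and $M_B(X,c)$ is a closed subvariety of $M_B(C,c)$.

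The restriction $\BB(X)\to\BB(C)$ is injective as well. To see this, choose finitely many tangent vectors, at distinct points of $X$, such that no nonzero element of $\BB(X)$ vanishes on all of them. In high degree there are smooth complete intersections tangent to these vectors, and injectivity is an open condition on the curve. So the Hitchin map of $X$ is the restriction of that of $C$. The space $M_{Dol}$ of the introduction is $M_{Dol}(c)$ for this curve.

\begin{prop}\label{prop:adm} $\Sigma^k_m(X,U,c)$ is an admissible subset of $M(c)$.
\end{prop}

\begin{proof} The space $X$ has the homotopy type of a finite complex. So the condition $\dim H^k(X,U\otimes V)\ge m$ defines a closed invariant subset of the variety of representations of type $c$. Semisimplification does not decrease the dimension of cohomology. Hence the image of this subset in $M_B(X,c)$ is $\Sigma^k_m(X,U,c)$, which is therefore Betti closed.

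A parabolic Higgs bundle on $(\bar X,D)$ with weights among those of $c$ is given by a vector bundle, flags in its restrictions to the components of $D$, and a logarithmic Higgs field. Such objects occur in countably many algebraic families. After stratifying the bases, we can assume that the characteristic numbers are constant in each family, and that the parabolic tensor product with the Higgs bundle of $U$ commutes with base change. Stability is an open condition, prescribing the eigenvalues of the graded residues is a closed one, and polystable bundles are sums of stable ones. By \ref{thm:corr}, the points of $M_B(X,c)$ are thus exactly the members of countably many algebraic families.

Restriction to $\bar C$ defines a morphism from the base of each family to $M_{Dol}(c)$. By \ref{prop:dol} and semicontinuity, the cohomological condition is Zariski closed on each base. So $\Sigma^k_m(X,U,c)$ is a countable union of Dolbeault constructible sets, and it is bialgebraic by \ref{lem:count}.

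Finally, the complexes in \ref{prop:dol} for $\theta$ and $t\theta$ are isomorphic, and $t(U\otimes V)=tU\otimes tV$. Hence
$$t\,\Sigma^k_m(X,U,c)=\Sigma^k_m(X,tU,c_t),$$
which is bialgebraic by the same argument.
\end{proof}

\begin{proof}[Proof of theorems \ref{thm:main} and \ref{thm:main2}] By \ref{prop:adm} and \ref{lem:bialg}, every irreducible component $Z$ is admissible, is irreducible for both structures, and has even dimension. Apply \ref{thm:lagr} and \ref{thm:lin}.
\end{proof}

\begin{cor} Theorem \ref{thm:ar} holds for all components, with or without stable points.
\end{cor}

\begin{proof} When $D=\emptyset$, the restriction map from Simpson's moduli space of Higgs bundles on $X$ to $M_{Dol}(c)$ is injective. It is proper, because the Hitchin map of $X$ is proper \cite{s2} and $\BB(X)\subseteq\BB(C)$. So a component of a support locus has the same normalization as its image $Z$. This normalization is an isomorphism over $Z^\circ$, which contains the general fibers.
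\end{proof}

Theorem \ref{thm:main} also has a consequence whose statement involves only the topology of $X$.

\begin{cor} Every irreducible component $Z$ of the affine variety $\Sigma^k_m(X,U,c)$ has even dimension $2d$. It contains a compact torus of real dimension $2d$ whose class in $H_{2d}(Z,\Q)$ is nonzero.
\end{cor}

\section{Examples}

\begin{ex} Let $n=1$, $D=\emptyset$ and $U=\C$. Then $Y_b=\bar C$, and $\delta$ is restriction of line bundles, which is injective on $\Pic^0(X)$. So $A_b$ is a fixed abelian subvariety $A$ of $\Pic^0(X)$. The general fibers of $Z$ are invariant under $A$, and hence so is $Z$. Every fiber has pure dimension $\dim A$, so it is a finite union of translates of $A$. The fiber over $0$ gives the theorem of Green and Lazarsfeld for the groups $\bigoplus_{p+q=k}H^q(X,\Omega^p_X\otimes L)$.
\end{ex}

\begin{ex} It is necessary to fix the type. For $X=\C^*$ and $n=1$, the whole character variety is $\C^*$. It has odd dimension, and the fibers of $h$ are the circles $|\zeta|=\mathrm{const}$.
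\end{ex}

\begin{ex} On a curve of any genus, the closure of a stratum is admissible. So \ref{thm:lagr} applies to the irreducible local systems with arbitrarily prescribed conjugacy classes at the punctures. It shows that the general Hitchin fibers of this space are already compact, even when the classes are not closed or when reducible local systems occur in the closure. Compare \cite{bkv,sww,ll}.
\end{ex}

\begin{ex} Let $X=(\mathbb P^1-\{0,1,\infty\})\times C'$, where $C'$ is a projective curve of positive genus. Let $H$ be the Legendre local system on the first factor, and let $c$ be the type of its pullback. Since $H$ is irreducible and is determined by its local characteristic polynomials, $M_B(X,c)$ consists of the external products of $H$ with rank one local systems on $C'$. The Higgs field of $H$ is nilpotent, so every spectral curve is a double copy of $\bar C$. The fibers of $h$ are copies of $\Pic^0(C')$. Up to translation, $\delta$ sends $L$ to the pullback of $L^{2}$. Thus the finite map in theorem \ref{thm:main2} need not be an embedding.
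\end{ex}

\end{document}
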